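\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ecal}{\mathcal E}
\newcommand{\mcal}{\mathcal M}
\newcommand{\zcal}{\mathcal Z}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newenvironment{remark}{\medskip\noindent{\it Remark:\/} }{\medskip}
\numberwithin{equation}{section}

\title{Balanced embeddings for cone metrics and nodal varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Donaldson's theorem on balanced embeddings to K\"ahler metrics with cone singularities along a simple normal crossing divisor, in every dimension and for all angles in $(0,2\pi]$. If the log K-energy is coercive, then the pair is asymptotically log Chow stable, and the balanced metrics subconverge in energy to minimizers of the log K-energy. The method also gives the asymptotic Chow stability of nodal varieties with coercive K-energy, in particular of nodal Calabi-Yau varieties. The proof is variational. It rests on a scalar curvature bound for almost balanced metrics, and on cutting the Kempf-Ness function along the divisor.
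\end{abstract}

\maketitle

\section{Introduction}

This paper is about the asymptotic stability of polarized varieties whose canonical metrics are singular.

Let $X$ be a projective manifold of dimension $n$, let $L$ be an ample line bundle, and fix a K\"ahler form $\omega\in c_1(L)$. Let $D_1,\dots,D_r$ be smooth divisors with normal crossings, and let $\beta\in[0,1)^r$. The cone angle along $D_a$ will be $2\pi(1-\beta_a)$. An inner product $H$ on $H^0(X,kL)$ defines, through an orthonormal basis, an embedding $\Phi:X\to\mathbb P^{N-1}$. Put $\iota[z]=z\otimes z^*/|z|^2$, and let $\omega_H\in c_1(kL)$ be the pull-back of the Fubini-Study form. We call $H$, or $\Phi$, \emph{$\beta$-balanced} if
\begin{equation}\label{e:bal}
\int_X\iota(\Phi)\frac{\omega_H^n}{n!}+\sum_a\frac{\beta_a}{2}\int_{D_a}\iota(\Phi)\frac{\omega_H^{n-1}}{(n-1)!}=C\cdot\Id .
\end{equation}
The solutions are the critical points of a Kempf-Ness function on the inner products of fixed determinant. When this function is proper, the pair is \emph{log Chow stable} at level $k$. For rational $\beta$ this is GIT stability of the collection of Chow points of $X$ and the $D_a$, by \cite{Zhang}.

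Let $\ecal^1$ be the space of $\omega$-psh functions of finite Monge-Amp\`ere energy $E$, and let $\mcal_\beta$ be the log K-energy on $\{E=0\}\subset\ecal^1$ (see Section 2). It is \emph{coercive} if there are $\sigma,C>0$ with
\begin{equation}\label{e:coer}
\mcal_\beta(\phi)\geq\sigma\sup\phi-C\qquad\text{for all }\phi\in\ecal^1\text{ with }E(\phi)=0 .
\end{equation}

\begin{theorem}\label{t:main}
Suppose $\mcal_\beta$ is coercive. Then for all large $k$ the pair is log Chow stable at level $k$, and $H^0(X,kL)$ has a $\beta$-balanced inner product $H_k$, unique up to scale. The suitably normalized potentials of $k^{-1}\omega_{H_k}$ are relatively compact in the strong topology of $\ecal^1$, and all their limits minimize $\mcal_\beta$.
\end{theorem}

\begin{cor}\label{c:main}
Let $\omega_\infty\in c_1(L)$ be a K\"ahler metric with cone angle $2\pi(1-\beta_a)$ along $D_a$. Assume one of the following.
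\begin{enumerate}
\item $\omega_\infty$ is K\"ahler-Einstein, and is the only such metric. (Uniqueness is automatic if the Einstein constant is $\leq0$.)
\item $\omega_\infty$ has constant scalar curvature in the sense of \cite{Zheng}, $r=1$, $c_1(D_1)\geq0$, and $\mathrm{Aut}(X,D_1)$ is discrete.
\end{enumerate}
Then $\beta$-balanced embeddings exist for all large $k$, and $k^{-1}\omega_{H_k}\to\omega_\infty$ in energy.
\end{cor}

Indeed, in these cases $\mcal_\beta$ is known to be coercive, with $\omega_\infty$ as its only minimizer. See \cite{Berman,BBJ} for (1) and \cite{Zheng} for (2).

Our second theorem lets the variety itself be singular. Here the K-energy is that of a log terminal variety, as in \cite{BJT}.

\begin{theorem}\label{t:nodal}
Let $(X,L)$ be a normal polarized variety of dimension $n\geq2$ with coercive K-energy. Suppose each singular point is an ordinary double point or, when $n=2$, a quotient singularity $\frac1p(1,1)$ with $p\leq5$. Then $(X,kL)$ is Chow stable for all large $k$.
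\end{theorem}

\begin{remark}
\begin{itemize}
\item The K-energy is coercive when $K_X\equiv\lambda L$ with $\lambda\geq0$ \cite{BBEGZ}, and for K\"ahler-Einstein Fano varieties with finite automorphism group \cite{Dar2}. Thus every polarized nodal Calabi-Yau variety is asymptotically Chow stable.
\item Some restriction on the singularities is necessary. By Mumford \cite{Mum}, a point of multiplicity $>(n+1)!$ destabilizes, and Odaka \cite{Od} found K\"ahler-Einstein orbifolds with such points. In particular $p\geq7$ cannot be allowed. We do not decide the case $p=6$. Section 6 treats a larger class of cone points.
\item With continuous automorphisms, a conical K\"ahler-Einstein metric does not imply asymptotic log Chow semistability \cite{Nak}.
\item The convergence we prove is in energy, hence as currents and as volume forms. We claim no pointwise description of the balanced metrics near the divisor.
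\end{itemize}
\end{remark}

The proof runs as follows. The Kempf-Ness function is convex, so its sublevel sets are connected. To prove properness it is therefore enough to show that the function is large on one large sphere. We do this by showing that, on bounded sets, a bound on the rescaled Kempf-Ness function forces compactness of the potentials as $k\to\infty$, and bounds the log K-energy of the limits.

First suppose $\beta=0$. Given $H$, we minimize the Kempf-Ness function plus a penalty for the distance to $H$. A minimizer is balanced up to $O(1/k)$. We show that this bounds its scalar curvature, so that the estimates of Chen-Cheng \cite{CC} can be used in a continuity argument. Thus $H$ is close to a metric of bounded geometry with controlled K-energy.

In general we remove the divisors one at a time, by passing to the sections that vanish to order $m\leq\delta k$ along $D_a$. The discarded sections live on $D_a$. We compare their contribution with an integral over the order of vanishing. The trapezoid rule would lose $\frac12\log k$ for each section, which is too much. We recover this amount as entropy, by spreading each order of vanishing over about $\sqrt k$ neighboring integers.

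The question comes from Donaldson's theorem \cite{D1}, which treats smooth metrics of constant scalar curvature by perturbing an approximately balanced embedding. J. Sun and S. Sun \cite{SS1} describe its extension to singular metrics as a longstanding problem. As a first step they solve a model equation on $(\mathbb C,0)$ with a fixed volume form, studied further in \cite{S23}. Our argument does not require the solution of a model equation.

Earlier results include the asymptotic Chow stability of weighted pointed curves \cite{LW} and of canonical surfaces \cite{Gie}, and almost balanced embeddings of curves with cusps \cite{SS2}. In higher dimensions, cone metrics of constant scalar curvature were known to imply log K-polystability \cite{AHZ}. The local obstruction is studied in \cite{MS}. Convergence in energy was proved in \cite{BBGZ} for metrics balanced with respect to a fixed or (anti)canonical volume form. That is a different equation, whose limit functional has no entropy term. We borrow the comparison of the Kempf-Ness function with the K-energy at a smooth potential from \cite{D2,CS}. Filtering by order of vanishing and using the trapezoid rule goes back to Mumford's treatment of curves \cite{Mum}.

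Section 2 collects the functionals and the known results that we need. Section 3 proves the compactness theorem without divisors. Section 4 contains the cutting inequality. Theorem \ref{t:main} is proved in Section 5, and Theorem \ref{t:nodal} in Section 6.

\section{The Kempf-Ness function and the log K-energy}

\subsection{Energies}
We normalize $dd^c$ so that multiplying a hermitian metric by $e^{-u}$ adds $dd^cu$ to its Chern form. Let $Z$ be a compact K\"ahler manifold of dimension $d$, possibly disconnected, and let $\alpha,\theta$ be closed real $(1,1)$-forms. Put $\alpha_u=\alpha+dd^cu$, $\MA(u)=\alpha_u^d/d!$ and
$$E_Z(u)=\int_0^1\!\!\int_Zu\,\MA(tu)\,dt,\qquad E_Z^\theta(u)=\int_0^1\!\!\int_Zu\,\frac{\theta\wedge\alpha_{tu}^{d-1}}{(d-1)!}\,dt .$$
The form $\alpha$ is the one for which $u$ is regarded as a potential. We omit $Z$ when $Z=X$. The derivative of $E_Z$ in $u$ is $\MA(u)$, and its derivative in $\alpha$ in the direction $\theta$ is $E_Z^\theta$. On $\alpha$-psh functions $E_Z$ is increasing, and it is convex along subgeodesics.

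Let $s$ define a smooth divisor $Y\subset Z$, and let $\theta$ be the Chern form of a smooth metric on $\mathcal O(Y)$. The Poincar\'e-Lelong formula gives
\begin{equation}\label{e:PL}
E_Y(u)=E^\theta_Z(u)+\int_Z\log|s|^2\,(\MA(u)-\MA(0)).
\end{equation}
For $u$ of finite energy we take this as the definition of $E_Y(u)\in[-\infty,\infty)$.

For $\alpha$ K\"ahler on $X$, the space $\ecal^1(\alpha)$ is complete for the distance $d_1$ of \cite{Dar}. We use the following facts, collected in \cite[\S1.2]{BJT}.
\begin{itemize}
\item $E(\phi)-E(\psi)\leq\int(\phi-\psi)\MA(\psi)$, and $d_1(\phi,\psi)=E(\phi)-E(\psi)$ if $\phi\geq\psi$.
\item $d_1(\phi,\psi)$ is comparable to $\int|\phi-\psi|(\MA(\phi)+\MA(\psi))$, with dimensional constants.
\item On bounded sets, $\int|\phi-\psi|\,\alpha_{\phi_1}\wedge\dots\wedge\alpha_{\phi_n}\leq Cd_1(\phi,\psi)^{2^{-n}}$.
\end{itemize}
Our forms $\alpha$ will vary in a $C^\infty$-compact family of K\"ahler forms. Fix a K\"ahler form $\hat\alpha$ dominating all of them, and let $\hat d$ be the distance of $\ecal^1(\hat\alpha)$. The last two facts give $\ecal^1(\alpha)\subset\ecal^1(\hat\alpha)$, and $\hat d\leq Cd_1^{2^{-n}}$ on bounded sets. Together with integration by parts, they also show that the mixed integrals
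$$\int\phi_0\,(\theta_1+dd^c\phi_1)\wedge\dots\wedge(\theta_n+dd^c\phi_n)$$
are bounded and uniformly continuous when the $\phi_i$ vary in a $\hat d$-bounded set and the smooth closed forms $\theta_i$ are bounded. \emph{Strong convergence} means convergence for $\hat d$. For fixed $\alpha$ this is the usual convergence in energy.

Let $s_a$ define $D_a$. Choose metrics with $|s_a|\leq1$ and Chern forms $\theta_a$. Put
$$\mcal_\beta(\phi)=\int_X\log\frac{\MA(\phi)}{\MA(0)}\,\MA(\phi)-E^{\Ric\,\alpha}(\phi)+\sum_a\beta_aE_{D_a}(\phi),$$
with the value $+\infty$ if the entropy is infinite. On $\{E=0\}$ this is the log K-energy. By \eqref{e:PL}, $\mcal_\beta$ is the entropy relative to the finite measure $\prod|s_a|^{-2\beta_a}\MA(0)$, plus mixed integrals and a constant. Hence it is strongly lower semicontinuous in $(\alpha,\phi)$. Similarly $E_{D_a}$ is upper semicontinuous. By \cite{BDL}, every $\phi\in\ecal^1$ is a strong limit of smooth K\"ahler potentials along which $\mcal_\beta$ converges to $\mcal_\beta(\phi)$.

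\subsection{Inner products}
Let $\Lambda$ be a hermitian line bundle on $Z$ with Chern form $k\alpha$, where $k$ is large and $\alpha$ lies in a compact family as above. For a K\"ahler potential $\psi$ of $\alpha$ put
$$\Hilb(\psi)=\int_Z|\cdot|^2e^{-k\psi}\,k^d\MA(\psi),\qquad H_\Lambda=\Hilb(0).$$
For an inner product $H$ on $H^0(Z,\Lambda)$ with orthonormal basis $(\sigma_i)$, put
$$u_H=\log\sum|\sigma_i|^2,\qquad\phi_H=\frac{u_H}{k},\qquad\ell(H)=\log\det(H/H_\Lambda),\qquad\mu(H)_{ij}=\int_Z\sigma_i\bar\sigma_je^{-u_H}\MA(u_H).$$
Here $u_H$ is a potential for $k\alpha$ and $\phi_H$ is one for $\alpha$, so that $E_Z(u_H)=k^{d+1}E_Z(\phi_H)$.

Given $K$ and $H$, choose a $K$-orthonormal basis $(\sigma_i)$ such that $(e^{\lambda_i/2}\sigma_i)$ is $H$-orthonormal. The numbers $\lambda_i=\lambda_i(K,H)$ are the \emph{weights}. The bases $(e^{t\lambda_i/2}\sigma_i)$ define the geodesic $H_t$ from $K$ to $H$, and $u_{H_t}$ is a subgeodesic. We use the distance $d(K,H)=\sum|\lambda_i|$ and write $\|H\|=d(H_\Lambda,H)$. For $K=H_\Lambda$ we have $\ell(H)=-\sum\lambda_i$, and integrating $e^{u_H}$ gives $\lambda_{\max}\leq\sup u_H+C\log k$. Hence
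\begin{equation}\label{e:norm}
|\ell(H)|\leq\|H\|\leq\ell(H)+C_Bk^{d+1}\qquad\text{if }u_H\leq Bk.
\end{equation}

On $X$ we define
$$F(H)=E(u_H)+\ell(H),\qquad F_\beta(H)=F(H)+\sum_a\frac{\beta_a}2E_{D_a}(u_H).$$
Both are geodesically convex, and
\begin{equation}\label{e:grad}
\frac{d}{dt}\Big|_{t=0}F(H_t)=\sum\lambda_i(\mu(K)_{ii}-1).
\end{equation}
For $\Lambda=kL$, the restriction of $F_\beta$ to $\{\ell=0\}$ is the Kempf-Ness function of \eqref{e:bal}.

We have $u_{\Hilb(\psi)}=k\psi+\log\rho$, where $\rho$ is the Bergman density. Write $S(\psi)=\mathrm{tr}_{\alpha_\psi}\Ric\,\alpha_\psi$. The Bergman kernel expansion says that
$$\rho=1+\frac{S(\psi)}{2k}+O(k^{-2})\quad\text{in }C^2 .$$
Its construction is local \cite{BBS}, and it is uniform when $\alpha_\psi$ varies in a $C^\infty$-compact family of K\"ahler forms. It shows that $\mu(\Hilb(\psi))$ is a Toeplitz matrix with symbol $1-S(\psi)/2k+O(k^{-2})$. Also
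$$\frac d{dt}\ell(\Hilb(t\psi))=\int(-k\psi+\mathrm{tr}_{\alpha_{t\psi}}dd^c\psi)\,\rho\,k^n\MA(t\psi).$$
As in \cite{D2,CS}, we obtain for large $k$
\begin{gather}
\ell(\Hilb(\psi))=-k^{n+1}E(\psi)+O(k^n),\qquad 2k^{-n}F_\beta(\Hilb(\psi))=\mcal_\beta(\psi)+O(k^{-1}),\label{e:limit}\\
F(H)\geq F(\Hilb(\psi))-k^{-1}(1+\sup|S(\psi)|)\,d(\Hilb(\psi),H)\quad\text{for all }H.\label{e:tangent}
\end{gather}
In particular there is $C_0$ such that
\begin{equation}\label{e:zero}
\|\mu(H_\Lambda)-\Id\|_{op}\leq C_0/k,\qquad F(H)\geq-C_0(k^{-1}\|H\|+k^{n-1}).
\end{equation}

\section{A priori bounds}

Let $\Lambda_k$ be hermitian line bundles on $X$ with Chern forms $k\alpha_k$, where $\alpha_k$ converges smoothly to a K\"ahler form. The index $k$ may run through any infinite set of positive integers. The goal of this section is

\begin{theorem}\label{t:smooth}
Let $H_k$ be inner products on $H^0(X,\Lambda_k)$ with $\|H_k\|\leq Bk^{n+1}$ and $F(H_k)\leq Bk^n$. Then $F(H_k)=O(k^n)$, and the potentials $\phi_{H_k}$ are strongly relatively compact. If they converge to $\phi$, then
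$$\mcal_0(\phi)\leq\liminf2k^{-n}F(H_k).$$
\end{theorem}

We drop the index on $\Lambda_k$ and $\alpha_k$. We measure a K\"ahler potential by $[\psi]=\|\psi\|_{C^{3,1/2}}+\sup\mathrm{tr}_{\alpha_\psi}\alpha$.

\subsection{Almost balanced metrics}
The point of the next lemma is that the bound does not depend on $M$.

\begin{lem}\label{l:scalar}
Suppose $[\phi_K]\leq M$ and $\|\mu(K)-\Id\|_{op}\leq A/k$. If $k\geq k_0(M,A)$, then $|S(\phi_K)|\leq C_nA+1$, where $C_n$ depends only on $n$.
\end{lem}

\begin{proof}
The constants in $O(\cdot)$ may depend on $M$ and $A$. Fix a point of $X$. After a quadratic change of coordinates, $\alpha_{\phi_K}$ has a local potential $|y|^2+O(|y|^{7/2})$. Put $z=\sqrt k\,y$ and $r_k=k^{1/100}$. In a suitable frame, a $K$-orthonormal basis is a holomorphic vector function $\sigma$ with
$$|\sigma(z)|^2=e^{|z|^2+R(z)},\qquad R=O(k^{-3/4}|z|^{7/2})=O(k^{-0.7})\quad\text{for }|z|\leq5r_k .$$
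For $|z_0|\leq5r_k-1$, the function $\sigma(z)e^{-\bar z_0\cdot z+|z_0|^2/2}$ has squared norm $e^{|z-z_0|^2+R}$. Apply the Cauchy estimates on the unit ball about $z_0$. They bound each derivative of $R$ by a constant depending only on $n$ and the order. For any matrix $T$, they also bound each derivative of $\langle T\sigma,\sigma\rangle/|\sigma|^2$ by such a constant times $\|T\|_{op}$.

By interpolation, each derivative of $R$ is $O(k^{-2/3})$ on $|z|\leq4r_k$. We cut $R$ off between the radii $3r_k$ and $4r_k$, and regard it as a function on $\mathbb C^n$ with the same bounds.

The Gram matrix of $\sigma$ for $\Hilb(\phi_K)$ is $\mu(K)$. So the Bergman density of $\Hilb(\phi_K)$ is $\rho=\langle\mu(K)^{-1}\sigma,\sigma\rangle/|\sigma|^2$. Therefore, on $|z|\leq4r_k$,
\begin{equation}\label{e:rho}
\|\rho-1\|_{C^j}\leq C_{n,j}A/k\quad\text{for every }j.
\end{equation}

We now compute $\rho$ in terms of $R$. Let $\Delta=\sum\partial_i\bar\partial_i$, so that $e^\Delta$ is convolution with $\pi^{-n}e^{-|z|^2}$. On $|z|\leq3r_k$, the measure defining $\Hilb(\phi_K)$ has Lebesgue density $\pi^{-n}e^{-|z|^2}(1+w)$, where
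$$w=e^{-R}\det(\delta_{ij}+R_{i\bar j})-1=\Delta R-R+O(k^{-4/3}).$$
For $|z_0|\leq2r_k$ we have, up to errors $O(k^{-\infty})$,
$$\frac1{1+e^\Delta w(z_0)}\leq e^{R(z_0)}\rho(z_0)\leq e^\Delta\Big(\frac1{1+w}\Big)(z_0).$$
The upper bound follows from the mean value identity for the Gaussian weight on $B(z_0,r_k)$ and the Cauchy-Schwarz inequality. For the lower bound, cut off $e^{\bar z_0\cdot z-|z_0|^2/2}$ between the distances $r_k/2$ and $r_k$ from $z_0$. By H\"ormander's estimate, a correction of norm $O(k^{-\infty})$ makes it a global holomorphic section. The correction is holomorphic near $z_0$, so it is also pointwise negligible there.

Put $b(\lambda)=1-(1+\lambda)e^{-\lambda}$ and $f=b(-\Delta)R=R-e^\Delta(R-\Delta R)$. We have shown that
$$\rho-1+f=O(k^{-4/3})\quad\text{on }|z|\leq2r_k.$$
All derivatives of the left side are bounded. By interpolation it is $o(1/k)$ in $C^4$ on $|z|\leq r_k$. With \eqref{e:rho}, this gives $|f|+|\Delta^2f|\leq(C_nA+o(1))/k$ on that ball.

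On $[0,\infty)$ the function $b$ vanishes only at $0$, and to order exactly two. Put $c(\lambda)=\lambda^2(1-b(\lambda))/b(\lambda)$. Then $c(-\Delta)$ is convolution with a Schwartz function, and
$$\Delta^2R=\Delta^2f+c(-\Delta)f .$$
Since $f$ is bounded on $\mathbb C^n$, the region $|z|>r_k$ contributes $O(k^{-\infty})$ at the origin. Hence $|\Delta^2R(0)|\leq(C_nA+o(1))/k$. Finally, $S(\phi_K)=-k\Delta^2R(0)+O(k^{-1/3})$ at our point.
\end{proof}

\begin{lem}\label{l:energy}
Under the same hypotheses, $\mcal_0(\phi_K)\leq2k^{-n}F(K)+o(1)$, uniformly for fixed $M$ and $A$.
\end{lem}

\begin{proof}
Mollify $\phi_K$ at a small scale $\eta$, using charts and an even kernel. The result $\psi$ satisfies
$$\|\psi-\phi_K\|_{C^0}\leq C\eta^2,\qquad\|\psi-\phi_K\|_{C^2}\leq C\eta,\qquad\|\psi\|_{C^3}\leq C,\qquad\|\psi\|_{C^4}\leq C/\eta .$$
Thus $|S(\psi)|\leq C/\eta$ and $|\mcal_0(\psi)-\mcal_0(\phi_K)|\leq C\eta$. Since $\Hilb(\phi_K)$ and $K$ agree up to a factor $1+O(1/k)$, we have $d(\Hilb(\psi),K)\leq Ck^n(k\eta^2+1)$. For fixed $\eta$, the potential $\psi$ is bounded in $C^\infty$. So \eqref{e:limit} and \eqref{e:tangent} give $2k^{-n}F(K)\geq\mcal_0(\phi_K)-C\eta-o(1)$. Let $\eta\to0$.
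\end{proof}

\begin{lem}\label{l:dist}
If $\|\mu(K)\|_{op}\leq2$, then $k^{n+1}d_1(\phi_K,\phi_H)\leq F(H)-F(K)+5d(K,H)$ for every $H$.
\end{lem}

\begin{proof}
Let $\dot v$ be the initial speed of the weak geodesic from $u_K$ to $u_H$. By \cite{Dar}, the left side equals $\int|\dot v|\MA(u_K)$. Moreover
$$\int\dot v\,\MA(u_K)=E(u_H)-E(u_K)=F(H)-F(K)+\sum\lambda_i .$$
The subgeodesic $u_{H_t}$ lies below the geodesic, so $\dot v\geq-\sum|\lambda_i||\sigma_i|^2e^{-u_K}$. The negative part of $\dot v$ therefore has integral at most $2d(K,H)$.
\end{proof}

\subsection{A penalized problem}

\begin{proof}[Proof of Theorem \ref{t:smooth}]
Write $H=H_k$. By \eqref{e:zero}, $F(H)=O(k^n)$. Fix $A\geq\max(1,2C_0)$ and put
$$g(x)=\sqrt{1+x^2}-1,\qquad G(K,H)=\sum_ig\big(\lambda_i(K,H)/k\big).$$
We have $G\geq d(K,H)/k-Ck^n$. By Lidskii's inequality, $G$ is $k^{-1}$-Lipschitz in $K$.

The function $G$ is also geodesically convex in $K$. Indeed, the largest weight is the supremum over $\sigma$ of the convex functions $\log(|\sigma|_K^2/|\sigma|_H^2)$. Passing to exterior powers, the sum of the $j$ largest weights is convex, while the sum of all weights is affine. Convexity of $G$ follows by majorization.

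Choose an $H_\Lambda$-orthonormal basis in which $\mu(H_\Lambda)$ is diagonal, with entries $\mu_i$. Let $H^0$ have weights $kx_i$ in this basis, where $g'(x_i)=k(\mu_i-1)/A$. By \eqref{e:zero}, $|x_i|\leq1$. By \eqref{e:grad}, $H_\Lambda$ is a critical point of $F+AG(\cdot,H^0)$, hence a minimizer.

Let $H^t$, $t\in[0,1]$, be the geodesic from $H^0$ to $H$. Then $\|H^t\|\leq Ck^{n+1}$. By \eqref{e:zero}, the convex functions $F+AG(\cdot,H^t)$ are proper, uniformly in $t$. Let $\mathcal K$ be the union of their sets of minimizers. The pairs $(t,\text{minimizer})$ form a compact set whose fibers over $[0,1]$ are non-empty and connected. So $\mathcal K$ is connected.

For $K\in\mathcal K$, comparison with $H_\Lambda$ and the Lipschitz property of $G$ give
\begin{equation}\label{e:K}
\|K\|\leq C_Ak^{n+1},\qquad F(K)\leq C_Ak^n,\qquad\|\mu(K)-\Id\|_{op}\leq A/k .
\end{equation}
Lemma \ref{l:dist}, with base point $H_\Lambda$, then bounds $d_1(0,\phi_K)$. This bounds $|\sup\phi_K|$ and $|E^{\Ric\,\alpha}(\phi_K)|$.

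Suppose that $K\in\mathcal K$, that $[\phi_K]\leq M$, and that $k\geq k_0(M,A)$. By Lemmas \ref{l:scalar} and \ref{l:energy}, the scalar curvature and the entropy of $\phi_K$ are bounded independently of $M$. By Chen-Cheng \cite[II, \S3]{CC}, these two bounds control the $W^{4,p}$ norm of the normalized potential for every $p<\infty$, and the sup norm of the logarithm of the volume ratio. Their constants are uniform over a compact family of background metrics. Hence $[\phi_K]\leq M_0$, where $M_0$ depends on $A$ but not on $M$.

We may assume $[\phi_{H_\Lambda}]\leq M_0$. Take $M=2M_0$. Since $\mathcal K$ is connected, $[\phi_K]\leq M_0$ on all of $\mathcal K$ for large $k$.

Now let $K$ be a minimizer for $t=1$. Then $F(K)+AG(K,H)\leq F(H)$. By \eqref{e:zero}, $F(K)\geq-Ck^n-C_0G(K,H)$, with $C$ independent of $A$. So $G(K,H)\leq Ck^n/A$. Since $|x|\leq g(x)+\sqrt{2g(x)}$, we get $d(K,H)\leq Ck^{n+1}A^{-1/2}$. Lemmas \ref{l:energy} and \ref{l:dist} now give
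$$[\phi_K]\leq M_0(A),\qquad d_1(\phi_K,\phi_H)\leq CA^{-1/2}+o(1),\qquad\mcal_0(\phi_K)\leq2k^{-n}F(H)+o(1).$$
As $A$ is arbitrary, the sequence $\phi_{H_k}$ is totally bounded for $\hat d$. The asserted inequality follows from the lower semicontinuity of $\mcal_0$, on letting $k\to\infty$ and then $A\to\infty$.
\end{proof}

\section{Cutting along a divisor}

For $t\in\mathbb R^r$ and $j\in\mathbb Z^r$ put
$$\Omega_t=k\omega-\sum t_a\theta_a,\qquad\Lambda_j=kL-\sum j_aD_a .$$
Fix $0<\delta_0\leq\frac14$ such that $\omega/2\leq\Omega_t/k\leq2\omega$ for $t\in[0,2\delta_0k]^r$. Let $Z$ be either $X$ or an intersection of some of the $D_a$, and let $d=\dim Z$. Throughout, $k$ is large.

Cutting produces averages of potentials on $Z\cap D_a$, and these must be cut again along the other divisors. We therefore work with the following objects. A \emph{system} $\mathbf H$ on $Z$, with constant $B$, consists of:
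\begin{itemize}
\item a finite set $J\subset\mathbb Z^r\cap[0,\delta_0k]^r$, and inner products $H_j$ on $H^0(Z,\Lambda_j)$ with $u_{H_j}\leq Bk$, for $j\in J$;
\item a finite measure $\nu$ on the probability vectors $p=(p_j)_{j\in J}$ such that, with $t(p)=\sum p_jj$, for every $j\in J$
\end{itemize}
\begin{equation}\label{e:moments}
w_j:=\int p_j\,d\nu\leq B,\qquad\Big|\int p_j(t(p)-j)\,d\nu\Big|\leq B,\qquad\int p_j|t(p)-j|^2d\nu\leq Bk.
\end{equation}
A single inner product is a system, with $\nu$ a unit mass. By Taylor's formula, for any polynomial $P$ of bounded degree and coefficients,
\begin{equation}\label{e:poly}
\int p_jP(t(p)/k)\,d\nu=w_jP(j/k)+O(1/k).
\end{equation}

We consider coefficients $\gamma\in[0,1]^r$, and allow $\gamma_a\neq0$ only if $D_a$ is not one of the divisors defining $Z$ and $j_a=0$ for all $j\in J$. The function $u_p=\sum p_ju_{H_j}$ is $\Omega_{t(p)}$-psh. Put
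$$E_{Z,\gamma}=E_Z+\sum_a\frac{\gamma_a}2E_{Z\cap D_a},\qquad F_\gamma(\mathbf H)=\int E_{Z,\gamma}(u_p)\,d\nu+\sum_jw_j\ell(H_j).$$
The constants below depend only on $B$ and the fixed geometric data.

\begin{prop}\label{p:lower}
Every system satisfies $F_\gamma(\mathbf H)\geq-Ck^{-1}\sum_j(\|H_j\|+k^{d+1})$.
\end{prop}

To state the cutting inequality, suppose $d\geq1$ and $\gamma_a=1$. Write $D,s,\theta$ for $D_a,s_a,\theta_a$, and put $Y=Z\cap D$. Let $\gamma'$ be $\gamma$ with $\gamma_a$ replaced by $0$.

An inner product $H$ on $H^0(Z,\Lambda)$ induces $H^{(i)}$ on $H^0(Z,\Lambda-iD)$, through multiplication by $s^i$. In turn $H^{(i)}$ induces a quotient inner product $H^{[i]}$ on $H^0(Y,\Lambda-iD)$, the restriction map being onto by Kodaira vanishing. We have
\begin{equation}\label{e:below}
u_{H^{(i)}}+i\log|s|^2\leq u_H,\qquad u_{H^{[i]}}=u_{H^{(i)}}|_Y .
\end{equation}
On each component of $Z$, the supremum of a $2k\omega$-psh function exceeds its mean by at most $Ck$. So all these potentials are $\leq Ck$. In particular the $H_j^{(m)}$, with the same $\nu$, form a system $\mathbf H^{(m)}$.

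\begin{prop}\label{p:cut}
For $1\leq m<\delta_0k$,
$$F_\gamma(\mathbf H)\geq F_{\gamma'}(\mathbf H^{(m)})-\frac12\sum_jw_j\ell(H_j^{[m]})-\frac Ck\sum_j\sum_{i\leq m}\|H_j^{[i]}\|-C|J|k^{d-1}m\log\frac km .$$
\end{prop}

The two propositions will be proved together, after three lemmas.

\subsection{Upper bounds for determinants}

\begin{lem}\label{l:det}
Let $\Lambda=\Lambda_j$ and $\Omega=\Omega_j$, with $j\in[0,\delta_0k]^r$. Put $\vol(Y)=\int_Y\Omega^{d-1}/(d-1)!$. For every $H$,
$$\ell(H^{(1)})+\ell(H^{[0]})\leq\ell(H)+\int_Z\log|s|^2\frac{\Omega^d}{d!}+\frac12\vol(Y)\log k+Ck^{d-1}.$$
\end{lem}

\begin{proof}
Determinants are multiplicative in exact sequences, so $\ell(H^{(1)})+\ell(H^{[0]})-\ell(H)$ does not depend on $H$. We take $H=H_\Lambda$.

Fix a smooth function $\chi(x)\geq\max(x,1)$ that equals $x$ for $x\geq2$. Put $\epsilon=C_1/k$ and
$$v=-\log\big(\epsilon\chi(|s|^2/\epsilon)\big)\geq0 .$$
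Outside the tube $T=\{|s|^2<2\epsilon\}$, which has volume $O(\epsilon)$, we have $v=-\log|s|^2$ and $dd^cv=\theta$. On $T$ we have $v=\log(1/\epsilon)+O(1)$ and $|dd^cv|\leq C/\epsilon$. Fix $C_1$ so large that $\pm dd^cv\leq\Omega/20$.

Consider the metric $|s|_*^2=|s|^2e^v\leq1$ on $\mathcal O(D)$. Its Chern form lies between $\pm\Omega/10$. The Ohsawa-Takegoshi-Manivel theorem \cite{Dem} therefore extends each $\sigma\in H^0(Y,\Lambda)$ to a section $\tilde\sigma$ with
$$\int_Z|\tilde\sigma|^2\omega^d\leq C\int_Y\frac{|\sigma|^2}{|ds|_*^2}\,\omega^{d-1}\leq\frac Ck\int_Y|\sigma|^2\omega^{d-1}.$$
So $H^{[0]}$ is at most a constant times the reference inner product on $Y$, and $\ell(H^{[0]})\leq Ck^{d-1}$.

For $H^{(1)}$ we use a convexity argument from the proof of Moser-Trudinger inequalities in \cite{BB}. Let $\Omega'=\Omega-\theta+\Ric(\Omega-\theta)$, a Chern form of $\Lambda-D-K_Z$. Let $v_t\geq0$ be the weak geodesic of $\Omega'$-psh functions from $0$ to $v$. On $H^0(Z,\Lambda-D)$ put
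$$K_t=\int_Z|\cdot|^2e^{-v_t}(\Omega-\theta)^d/d! .$$
Then $H^{(1)}\leq(1+C/k)K_1$. By Berndtsson's theorem \cite{Bern}, $-\ell(K_t)$ is convex in $t$. The Bergman density of $K_0$ is $1+O(1/k)$, and $\dot v_0\geq0$. Hence
$$-\ell(K_1)\geq\Big(1-\frac Ck\Big)\int_Z\dot v_0\frac{\Omega'^d}{d!}=\Big(1-\frac Ck\Big)E_Z(v),$$
where
$$E_Z(v)=\sum_{i=0}^d\frac{1}{(i+1)!(d-i)!}\int_Zv\,(dd^cv)^i\wedge\Omega'^{d-i}.$$
The term $i=0$ is $-\int\log|s|^2\,\Omega^d/d!+O(k^{d-1})$. For $i\geq1$, the form $(dd^cv)^i-\theta^i$ is supported in $\overline T$, has size $O(k^i)$, and is cohomologous to $-\theta^i$. Thus
$$\int_Zv\,(dd^cv)^i\wedge\Omega'^{d-i}=-\log k\int_Z\theta^i\wedge\Omega'^{d-i}+O(k^{d-1}).$$
The term $i=1$ contributes $-\frac12\vol(Y)\log k+O(k^{d-1})$, and the others contribute $O(k^{d-1})$. The lemma follows.
\end{proof}

Iterating the lemma and using \eqref{e:norm}, we find that if $u_H\leq Bk$ and $m\leq\delta_0k$, then
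\begin{equation}\label{e:sumnorm}
\|H^{(m)}\|+\sum_{i<m}\|H^{[i]}\|\leq\|H\|+Ck^{d+1}.
\end{equation}

\subsection{Lower bounds for energies}
The next lemma holds in the general setting of \eqref{e:PL}.

\begin{lem}\label{l:slice}
Let $u$ be $\Omega$-psh, let $u'$ be $(\Omega-m\theta)$-psh, and let $f_\tau$, $\tau\in[0,m]$, be a continuous family of $(\Omega-\tau\theta)$-psh functions. Assume that all are smooth, and that
$$u'+m\log|s|^2\leq u,\qquad f_\tau+\tau\log|s|^2\leq u.$$
Then
$$E_Z(u)\geq E_Z(u')+\int_0^m\Big(E_Y(f_\tau)+\int_Z\log|s|^2\frac{(\Omega-\tau\theta)^d}{d!}\Big)d\tau .$$
\end{lem}

\begin{proof}
Divide $[0,m]$ into intervals of length $h$. Put $W_m=u'$. At the other nodes, in decreasing order, let $W_\tau$ be a regularized maximum of $f_\tau$ and $W_{\tau+h}+h\log|s|^2$, exceeding the maximum by at most $h^2$. These functions are smooth and $(\Omega-\tau\theta)$-psh, and $W_0\leq u+mh$.

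Interpolate linearly between the nodes. Then $\dot W_\tau\leq-\log|s|^2$, and \eqref{e:PL} gives
$$\frac d{d\tau}E_Z(W_\tau)=\int_Z\dot W_\tau\MA(W_\tau)-E_Z^\theta(W_\tau)\leq-E_Y(W_\tau)-\int_Z\log|s|^2\frac{(\Omega-\tau\theta)^d}{d!}.$$
Except on the last interval, $W_\tau\geq f_\tau-o(1)$ as $h\to0$. On the last interval $W_\tau$ is bounded below. Integrate, use the monotonicity of $E_Y$ and $E_Z$, and let $h\to0$.
\end{proof}

For a probability vector $q$ write $\Ent(q)=-\sum q_i\log q_i\geq0$.

\begin{lem}\label{l:kernel}
For $1\leq m\leq k/4$ there are probability vectors $q^\tau$ on $\{0,\dots,m\}$, depending continuously on $\tau\in[0,m]$, with mean $\tau$ and the following properties.
\begin{enumerate}
\item $\int_0^mq_i^\tau d\tau$ equals $1+O(1/k)$ for $0<i<m$, and $\frac12+O(1/k)$ for $i=0,m$.
\item $\int_0^mq_i^\tau(\tau-i)\,d\tau=O(1)$, and $q_i^\tau=0$ unless $|\tau-i|\leq2\sqrt k$.
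\item $\int_0^m(\frac12\log k-\Ent(q^\tau))_+\,d\tau\leq Cm\log(k/m)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\xi$ be uniformly distributed on $[-1,1]$, and put $v(\tau)=\tau(m-\tau)/m$. The map $y=\tau+\xi v(\tau)/\sqrt k$ is a diffeomorphism of $[0,m]$. Define
$$q_i^\tau=\mathbb E\,(1-|y-i|)_+ .$$
This is a probability vector with mean $\tau$ and the stated support.

The inverse map has the form $\tau=m\Psi(y/m,\xi/\sqrt k)$, for a fixed smooth function $\Psi$ with $\Psi(x,0)=x$. Since $\mathbb E\xi=0$, for fixed $y$ we have
$$\mathbb E\,\frac{d\tau}{dy}=1+O(1/k),\qquad\mathbb E\Big[(\tau-y)\frac{d\tau}{dy}\Big]=O(m/k).$$
Changing variables from $\tau$ to $y$ gives (1) and (2).

For fixed $\tau$, the density of $y$ is at most $\sqrt k/2v(\tau)$, and so is every $q_i^\tau$. Hence $\frac12\log k-\Ent(q^\tau)\leq\log(k/2v(\tau))$. The right side is positive and has integral $m\log(k/2m)+2m$.
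\end{proof}

\begin{proof}[Proof of Propositions \ref{p:lower} and \ref{p:cut}]
We use induction on the number of non-zero $\gamma_a$. If $d=0$ the boundary terms vanish, and we may take $\gamma=0$.

\emph{Proposition \ref{p:lower} for $\gamma=0$.} Join each $H_{\Lambda_j}$ to $H_j$ by a geodesic, with weights $\lambda_{ji}$ and basis $\sigma_{ji}$. Along this path $F_0$ is convex. At the initial point all potentials are $O(1/k)$ in $C^2$, so $F_0=O(|J|k^{d-1})$ there. At the same point, \eqref{e:poly} gives
$$\int p_j\,\MA(u_p)\,d\nu=(w_j+O(1/k))\frac{\Omega_j^d}{d!}.$$
The initial derivative is therefore
$$\sum_{j,i}\lambda_{ji}\Big(\int_Z|\sigma_{ji}|^2(w_j+O(1/k))\frac{\Omega_j^d}{d!}-w_j\Big)\geq-\frac Ck\sum_j\|H_j\|,$$
and the claim follows.

\emph{Proposition \ref{p:cut}, assuming Proposition \ref{p:lower} for $\gamma'$.} Split $H^0(Z,\Lambda_j)$ orthogonally for $H_j$, according to the orders of vanishing $0,\dots,m-1$ and $\geq m$ along $Y$. Write $e^{u_{H_j}}=\sum_{i=0}^mb_{ji}$ accordingly. For $\epsilon>0$ put
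$$e^{v_{ji}}=|s|^{-2i}\Big(b_{ji}+\epsilon\sum_{l>i}b_{jl}\Big).$$
Then $v_{ji}$ is smooth and $(\Omega_j-i\theta)$-psh, and its restriction to $Y$ is the potential of $H_j^{[i]}$. Also $\sum_i|s|^{2i}e^{v_{ji}}\leq(1+m\epsilon)e^{u_{H_j}}$. By Jensen's inequality,
$$f_\tau=\sum_{j,i}p_jq_i^\tau v_{ji}+\Ent(q^\tau)-m\epsilon\qquad\text{satisfies}\qquad f_\tau+\tau\log|s|^2\leq u_p .$$

Apply Lemma \ref{l:slice} on $Z$ and on each $Z\cap D_b$ with $\gamma_b'>0$. We take for $u'$ the potential $u_p^{(m)}$ of the system $\mathbf H^{(m)}$, and let $\epsilon\to0$. Write $u_{p,\tau}=\sum p_jq_i^\tau v_{ji}|_Y$. The result is
\begin{equation}\label{e:cutE}
E_{Z,\gamma'}(u_p)\geq E_{Z,\gamma'}(u_p^{(m)})+\int_0^m\big(E_{Y,\gamma'}(u_{p,\tau})+I(t(p),\tau)\big)d\tau-Cmk^{d-1},
\end{equation}
where
$$I(t,\tau)=\int_Z\log|s|^2\frac{(\Omega_t-\tau\theta)^d}{d!}+\Ent(q^\tau)\int_Y\frac{(\Omega_t-\tau\theta)^{d-1}}{(d-1)!}.$$
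On $Z\cap D_b$ we have dropped the entropy term, which is non-negative. Since $u_p|_Y=u_{p,0}\leq Bk$, the remaining term of $E_{Z,\gamma}(u_p)$ satisfies
\begin{equation}\label{e:cutB}
\tfrac12E_Y(u_p)\geq\tfrac12E_{Y,\gamma'}(u_{p,0})-Ck^{d-1}.
\end{equation}
On the other hand, Lemma \ref{l:det} and Lemma \ref{l:kernel}(3) give
\begin{equation}\label{e:cutD}
\ell(H_j)\geq\ell(H_j^{(m)})+\sum_{i<m}\ell(H_j^{[i]})-\int_0^mI(j,\tau)\,d\tau-Ck^{d-1}m\log\frac km .
\end{equation}

Integrate \eqref{e:cutE} and \eqref{e:cutB} against $\nu$, and add \eqref{e:cutD} with weights $w_j$. By \eqref{e:poly} and $\Ent(q^\tau)\leq\log k$, the terms $I$ cancel up to $O(|J|mk^{d-1})$. Let $\nu'$ be the product of $\nu$ with the measure on $[0,m]$ consisting of $d\tau$ and a mass $\frac12$ at $0$. We obtain
$$F_\gamma(\mathbf H)\geq F_{\gamma'}(\mathbf H^{(m)})+\int E_{Y,\gamma'}(u_{p,\tau})\,d\nu'+\sum_j\sum_{i<m}w_j\ell(H_j^{[i]})-C|J|k^{d-1}m\log\frac km .$$

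By Lemma \ref{l:kernel}(1),(2), the $H_j^{[i]}$ with $i\leq m$ form a system on $Y$, with measure the image of $\nu'$ under $(p,\tau)\mapsto p\otimes q^\tau$. Its constant is controlled by $B$. Its masses in \eqref{e:moments} are $w_j+O(1/k)$ for $i<m$, and $w_j/2+O(1/k)$ for $i=m$. Applying Proposition \ref{p:lower} to this system proves Proposition \ref{p:cut}.

\emph{Proposition \ref{p:lower} for $\gamma$.} Choose $a$ with $\gamma_a>0$. As $E_Y(u_p)\leq Ck^d$, we may assume $\gamma_a=1$. By \eqref{e:sumnorm} there is $m$, with $1\leq m<\delta_0k$, such that
$$\sum_j\|H_j^{[m]}\|\leq\frac Ck\sum_j(\|H_j\|+k^{d+1}).$$
Use Proposition \ref{p:cut} with this $m$, the inductive bound for $F_{\gamma'}(\mathbf H^{(m)})$, and \eqref{e:sumnorm} again.
\end{proof}

\section{Convergence at large level}

We can now extend Theorem \ref{t:smooth} to pairs. For the induction we allow the bundles $\Lambda_{j(k)}$, where $j(k)\in\mathbb Z^r\cap[0,\delta_0k]^r$, the sequence $j(k)/k$ converges, and $j(k)_a=0$ whenever $\beta_a>0$. Write $\alpha_k=\Omega_{j(k)}/k$ and $\alpha=\lim\alpha_k$.

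\begin{theorem}\label{t:log}
Let $H_k$ be inner products on $H^0(X,\Lambda_{j(k)})$ with $\phi_{H_k}\leq B$, $\|H_k\|\leq Bk^{n+1}$ and $F_\beta(H_k)\leq Bk^n$. Then $F(H_k)=O(k^n)$, and the potentials $\phi_{H_k}$ are strongly relatively compact. If they converge to $\phi$, then
$$\mcal_\beta(\phi)\leq\liminf2k^{-n}F_\beta(H_k).$$
\end{theorem}

\begin{proof}
Write $H=H_k$ and $\phi_k=\phi_H$. Apply Proposition \ref{p:lower} with $\gamma_a=1$ where $\beta_a>0$, and $\gamma_a=0$ elsewhere. Subtracting $F_\beta(H)$ gives
$$\sum_{\beta_a>0}(1-\beta_a)E_{D_a}(\phi_k)\geq-C.$$
Each $E_{D_a}(\phi_k)$ is bounded above and each $\beta_a<1$, so all terms are bounded. With \eqref{e:zero} this gives $F(H)=O(k^n)$, and compactness follows from Theorem \ref{t:smooth}.

We prove the inequality by induction on the number of non-zero $\beta_a$, starting from Theorem \ref{t:smooth}. We may assume that $\phi_k\to\phi$ and that $k^{-n}F_\beta(H)$ converges. Fix $a$ with $\beta_a>0$, and use the notation $D,s,\theta,\beta'$ of Section 4. Upper semicontinuity gives
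\begin{equation}\label{e:usc}
E_D(\phi)\geq\limsup E_D(\phi_k)>-\infty .
\end{equation}
By \eqref{e:PL}, the integrals $\int\log|s|^2\MA(\phi_k)$ are bounded.

Fix a small $\delta>0$ and put $\bar m=\lfloor\delta k\rfloor$. Below, $k$ is large depending on $\delta$, the constants $C$ do not depend on $\delta$, and $\epsilon(\delta)$ denotes a quantity tending to $0$ with $\delta$.

\emph{Step 1: cutting moves the potential only a little.} Let $m\leq\bar m$ and $t=m/k$. Let $\phi^{(m)}=\phi_{H^{(m)}}$, a potential for $\alpha_k-t\theta$. Lemma \ref{l:det} gives
\begin{equation}\label{e:detsum}
\ell(H^{(m)})+\sum_{i<m}\ell(H^{[i]})\leq\ell(H)+k^{n+1}\Big(t\int_X\log|s|^2\frac{\alpha^n}{n!}+C\delta^2\Big).
\end{equation}
Since $\ell(H^{[i]})\geq-Ck^n$, we have $\ell(H^{(m)})\leq\ell(H)+C\delta k^{n+1}$. By \eqref{e:zero}, \eqref{e:sumnorm} and $F(H)=O(k^n)$,
\begin{equation}\label{e:Ediff}
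E(\phi^{(m)})-E(\phi_k)\geq k^{-n-1}\big(\ell(H)-\ell(H^{(m)})\big)-C/k\geq-C\delta .
\end{equation}
In particular $\phi^{(m)}$ stays in a bounded set.

Fix $b\geq1$ with $-\theta\leq(b-1)\alpha$, and put $\chi_m=\phi^{(m)}/(1+bt)$. This function is $\alpha_k$-psh. The energy $E(\phi^{(m)})$ is a polynomial in $t$ whose coefficients are mixed integrals of $\chi_m$. Hence
\begin{equation}\label{e:expand}
E(\phi^{(m)})=E(\chi_m)+bt\int\chi_m\MA(\chi_m)-tE^\theta(\chi_m)+O(t^2).
\end{equation}
It follows that $E(\chi_m)\geq E(\phi_k)-C\delta$. By \eqref{e:below},
\begin{equation}\label{e:chi}
\chi_m\leq\phi_k-t\log|s|^2-bt\chi_m .
\end{equation}
Therefore
$$E(\max(\chi_m,\phi_k))-E(\phi_k)\leq\int(\chi_m-\phi_k)_+\MA(\phi_k)\leq C\delta .$$
The triangle inequality through $\max(\chi_m,\phi_k)$ gives $d_1(\chi_m,\phi_k)\leq C\delta$. So both $\chi_m$ and $\phi^{(m)}$ lie within $\hat d$-distance $\epsilon(\delta)$ of $\phi$.

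\emph{Step 2: choice of $m$.} For large $k$, the function $\chi=\chi_{\bar m}$ is also $\alpha$-psh. Replacing $\alpha_k$ by $\alpha$ changes its mixed integrals by $o(1)$. By concavity at $\phi$ and \eqref{e:chi},
$$E(\chi)-E(\phi)\leq-\delta\int\log|s|^2\MA(\phi)-b\delta\int\chi\,\MA(\phi)+o(1).$$
Insert this in \eqref{e:expand}. By Step 1, the two terms containing $b$ cancel up to $\delta\epsilon(\delta)$, and
$$E(\phi^{(\bar m)})-E(\phi_k)\leq-\delta\Big(\int\log|s|^2\MA(\phi)+E^\theta(\phi)-\epsilon(\delta)\Big).$$
Together with \eqref{e:detsum}, \eqref{e:Ediff} and \eqref{e:PL}, this gives
$$\sum_{i<\bar m}\ell(H^{[i]})\leq\delta k^{n+1}\big(-E_D(\phi)+\epsilon(\delta)\big).$$
By \eqref{e:norm}, it follows that $\sum_{i<\bar m}\|H^{[i]}\|\leq C\delta k^{n+1}$. Moreover there is $m=m(k)$, with $1\leq m<\bar m$, such that
$$k^{-n}\ell(H^{[m]})\leq-E_D(\phi)+\epsilon(\delta).$$

\emph{Step 3: conclusion.} Apply Proposition \ref{p:cut} with this $m$, and with $\gamma$ obtained from $\beta$ by raising $\beta_a$ to $1$. Using \eqref{e:usc}, we get
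\begin{align*}
2k^{-n}F_\beta(H)&\geq2k^{-n}F_{\beta'}(H^{(m)})-k^{-n}\ell(H^{[m]})-(1-\beta_a)E_D(\phi_k)-\epsilon(\delta)\\
&\geq2k^{-n}F_{\beta'}(H^{(m)})+\beta_aE_D(\phi)-\epsilon(\delta).
\end{align*}
Pass to a subsequence along which $m/k$ converges. The induction hypothesis applies to $H^{(m)}$. It gives a limit $\phi_\delta$ of the $\phi^{(m)}$, with $\hat d(\phi_\delta,\phi)\leq\epsilon(\delta)$ and
$$\lim2k^{-n}F_\beta(H)\geq\mcal_{\beta'}(\phi_\delta)+\beta_aE_D(\phi)-\epsilon(\delta).$$
Let $\delta\to0$ and use the lower semicontinuity of $\mcal_{\beta'}$.
\end{proof}

\begin{prop}\label{p:proper}
In the setting of Theorem \ref{t:smooth} (with $\beta=0$) or of Theorem \ref{t:log}, suppose \eqref{e:coer} holds for the limit form. Then there is $R$ such that, for all large $k$ and all $H$ with $\ell(H)=0$:
\begin{enumerate}
\item if $F_\beta(H)\leq k^n$, then $\sup\phi_H<R$;
\item $F_\beta(H)\geq\frac{\sigma}{10}k^{n-1}\sup u_H-C_k$.
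\end{enumerate}
\end{prop}

\begin{proof}
Choose $R$ with $\sigma R\geq8$ and $\sigma R-C>\sigma R/2$. We claim that for large $k$,
$$F_\beta\geq\sigma Rk^n/4\qquad\text{on }\{\ell=0,\ \sup\phi_H=R\}.$$
Otherwise, by \eqref{e:norm}, the relevant theorem applies to a sequence in this set. It gives a limit $\phi$ with $\sup\phi=R$ and $\mcal_\beta(\phi)\leq\sigma R/2$. Also $E(\phi)=0$, because $k^{n+1}E(\phi_H)=F(H)=O(k^n)$. This contradicts \eqref{e:coer}.

Now suppose $\ell(H)=0$ and $\sup\phi_H\geq R$. Along the geodesic from $H_\Lambda$ to $H$ we have $\sup u_{H_t}=t\lambda_{\max}+O(\log k)$. So the geodesic meets the set above at a time $t_0\leq\min(1,2Rk/\lambda_{\max})$. Since $F_\beta(H_\Lambda)=O(k^{n-1})$, convexity gives
$$F_\beta(H)\geq\frac{\sigma Rk^n}{5t_0}.$$
This proves (1). It also proves (2) outside the compact set $\{\ell=0,\ \sup\phi_H\leq R\}$, which suffices.
\end{proof}

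\begin{proof}[Proof of Theorem \ref{t:main}]
Take $\Lambda=kL$. By Proposition \ref{p:proper}, $F_\beta$ is proper on $\{\ell=0\}$ for large $k$. So it has a minimizer $H_k$, which is $\beta$-balanced. If there were a second critical point, $F_\beta$ would be constant on the geodesic segment between them. By real analyticity it would be constant on the whole geodesic line, which contradicts properness.

We have $F_\beta(H_k)\leq F_\beta(H_\Lambda)\leq k^n$, so $\phi_{H_k}\leq R$. Thus Theorem \ref{t:log} applies, and every limit $\phi$ of the $\phi_{H_k}$ has $E(\phi)=0$.

Let $\psi$ be a smooth K\"ahler potential with $E(\psi)=0$. By \eqref{e:limit}, we have $\ell(e^c\,\Hilb(\psi))=0$ for some $c=O(1)$. By Riemann-Roch, this rescaling changes $F_\beta$ by $O(k^{n-1})$. Hence
$$\mcal_\beta(\phi)\leq\limsup2k^{-n}F_\beta(H_k)\leq\mcal_\beta(\psi).$$
By the approximation theorem of \cite{BDL}, $\phi$ minimizes $\mcal_\beta$ on $\{E=0\}$.
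\end{proof}

\section{Isolated singularities}

Let $Q$ be a rational homogeneous manifold of dimension $n-1\geq1$. Let $N$ be an ample line bundle on $Q$ with $-K_Q\equiv\varrho N$, so that $\varrho>0$. Put
$$h_i=h^0(Q,iN),\qquad V(\tau)=\frac{(\tau N)^{n-1}}{(n-1)!},\qquad a_i=\int_0^\infty(1-|\tau-i|)_+V(\tau)\,d\tau .$$
We call the vertex of the cone $\mathrm{Spec}\bigoplus_iH^0(Q,iN)$ \emph{admissible} if $h_i>a_i$ for all $i\geq0$. For $i=0$ this says $N^{n-1}<(n+1)!$, the strict form of Mumford's bound. Riemann-Roch and $\varrho>0$ improve admissibility to
\begin{equation}\label{e:gain}
h_i-a_i\geq2c_0(1+i)^{n-2}\qquad\text{for some }c_0>0 .
\end{equation}

For the singularity $\frac1p(1,1)$ we have $h_0-a_0=1-p/6$, and $h_i-a_i=1$ for $i\geq1$. It is admissible exactly when $p\leq5$, and $p=2$ is the ordinary double point. For an ordinary double point with $n\geq3$,
$$h_i=\frac{(2i+n-1)(i+1)\cdots(i+n-2)}{(n-1)!}\geq V(i+1)>a_i .$$
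So Theorem \ref{t:nodal} is a special case of

\begin{theorem}
Let $(X,L)$ be a normal polarized variety with coercive K-energy, all of whose singular points are analytically isomorphic to admissible vertices. Then $(X,kL)$ is Chow stable for all large $k$.
\end{theorem}

\begin{proof}
We first treat one singular point. Let $\pi:\tilde X\to X$ be the resolution with exceptional divisor $Q=\{s=0\}$, whose conormal bundle is $N$. We work on $\tilde X$ and omit $\pi^*$. Choose the Chern form $\theta$ of $\mathcal O(Q)$ so that $\omega-t\theta$ is K\"ahler for small $t>0$.

We have $K_{\tilde X}\equiv K_X+(\varrho-1)Q$. For rational $b$ with $\max(0,1-\varrho)<b<1$, the pair $(\tilde X,bQ)$ is klt and $-(K_{\tilde X}+bQ)$ is $\pi$-ample. For such resolutions, Boucksom-Jonsson-Trusiani \cite[Theorem A]{BJT} prove that coercivity on $X$ implies uniform coercivity in nearby K\"ahler classes of $\tilde X$. Thus \eqref{e:coer} holds for $\omega-t\theta$ and $\beta=0$, with $\sigma$ independent of the small $t>0$.

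We will choose small numbers $\epsilon,\delta>0$, then $\delta_1\in(0,\delta/2)$, and then take $k$ large. The constants $c,C>0$ are independent of all these choices. The symbols $\gtrsim$ and $\lesssim$ denote inequalities up to an additive constant that may depend on $k$ but not on the inner products.

For $0\leq i\leq2\delta k$, Kodaira vanishing shows that $H^0(\tilde X,kL-iQ)\to H^0(Q,iN)$ is onto. The bundle $kL-iQ$ is then globally generated along $Q$. It is also generated elsewhere, since $kL-\lfloor2\delta k\rfloor Q$ is very ample. So $H^{(i)}$ and $H^{[i]}$ are defined as in Section 4, and have smooth potentials. The choice of reference inner products no longer matters.

Let $N_m=h^0(\tilde X,kL-mQ)$ and $\kappa_m=(kL-mQ)^n/(n!N_m)$. The scale invariant Kempf-Ness function of $kL-mQ$ is
$$\zcal_m(K)=E(u_K)+\kappa_m\ell(K).$$
For $m\leq\delta k$, Riemann-Roch gives $|\kappa_m-1|\leq C/k$ and $|\kappa_m-\kappa_0|\leq C\delta/k$. Proposition \ref{p:proper}(2) applies to every sequence for which $m/k$ converges in $[\delta_1,\delta]$. Hence, for large $k$,
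\begin{equation}\label{e:outer}
\zcal_m(K)\gtrsim\frac ck\big(\ell(K)+N_m\sup u_K\big)\qquad\text{for }\delta_1k\leq m\leq\delta k .
\end{equation}

Let $H$ be an inner product on $H^0(X,kL)=H^0(\tilde X,kL)$, scaled so that $u=u_H$ has supremum $0$. Then all $\ell(H^{(i)})$ and $\ell(H^{[i]})$ are $\gtrsim0$. For suitable constants $C_k,C_k'$, the numbers
$$g_i=\frac{\ell(H^{[i]})+C_k}{h_i},\qquad P=\ell(H)+C_k'$$
are therefore positive and satisfy $\sum_{i\leq\delta k}h_ig_i\leq P$. We will show that $\zcal_0(H)\gtrsim cP/k$. This says that $\zcal_0$ is proper modulo scaling, which is Chow stability \cite{Zhang}.

\emph{Step 1: choice of $m$.} Put $G_m=\sum_{i<m}(1+i)^{n-2}g_i$. We claim that, if $\delta_1$ is small, some $m\in[\delta_1k,\delta k]$ satisfies
\begin{equation}\label{e:choice}
a_mg_m\leq\epsilon(G_m+P/k).
\end{equation}
Otherwise $G_m+P/k$ grows by a factor at least $1+c\epsilon/m$ at each step of this range. For $m\geq\delta k/2$ it is then at least $c(\delta/2\delta_1)^{c\epsilon}P/k$. This gives
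$$P\geq\sum_{\delta k/2\leq m\leq\delta k}a_mg_m\geq c\epsilon\delta(\delta/2\delta_1)^{c\epsilon}P,$$
which is false for small $\delta_1$.

\emph{Step 2: cutting.} For $i\geq1$, the space $H^0(Q,iN)$ is an irreducible representation, by the Borel-Weil theorem. An inner product invariant under a maximal compact subgroup is therefore balanced, and minimizes the Kempf-Ness function. Hence $E_Q(u_{H^{[i]}})\gtrsim-V(i)g_i$. For $i=0$, the potential $u_{H^{[0]}}$ is a constant $\gtrsim-g_0$.

Write $u^{(i)}=u_{H^{(i)}}$. For $\tau=i+x$ with $x\in[0,1]$, put $f_\tau=(1-x)u^{(i)}+xu^{(i+1)}$. On $Q$ all the background forms are multiples of $-\theta$. The concavity and homogeneity of $E_Q$ therefore give
$$E_Q(f_\tau)\gtrsim-V(\tau)\big((1-x)g_i+xg_{i+1}\big).$$
The function
$$u'=\log\big(e^{u^{(m)}}+e^{(u+u^{(2m)})/2}\big)$$
is $(k\omega-m\theta)$-psh, and $u'+m\log|s|^2\leq u+\log2$. Lemma \ref{l:slice} yields $E(u)\gtrsim E(u')-\sum_{i\leq m}a_ig_i$.

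By \eqref{e:gain}, we have $\kappa_0h_i-a_i\geq c_0(1+i)^{n-2}$ for $i\leq\delta k$, if $\delta$ is small. Put $T=-\sup u^{(m)}\gtrsim0$ and $P'=\ell(H^{(m)})-N_mT\gtrsim0$. Using the additivity of $\ell$, together with \eqref{e:outer} and \eqref{e:choice}, we get
\begin{equation}\label{e:final}
\zcal_0(H)\gtrsim\big(E(u')-E(u^{(m)})\big)+\frac ckP'+(c_0-\epsilon)G_m-(\epsilon+C\delta)\frac Pk .
\end{equation}

\emph{Step 3: control of $T$.} Put $T'=-\sup u^{(2m)}$. Rescale $H^{(m)}$ so that its potential has supremum $0$. Its $\ell$ becomes $P'$, and the induced inner products on $Q$ have $\ell\gtrsim0$. Additivity then gives $P'\gtrsim N_{2m}(T'-T)$.

The mean and the supremum of each of our potentials differ by a bounded amount. So the mean of $u'+T$ is $\gtrsim T-T'/2\gtrsim T/2-Ck^{-n}P'$. Consequently
$$d_1(u'+T,0)\gtrsim ck^nT-CP'.$$
On the other hand, $\zcal_m\gtrsim0$ gives $d_1(u^{(m)}+T,0)=-E(u^{(m)}+T)\lesssim2P'$. Since $u'\geq u^{(m)}$,
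$$E(u')-E(u^{(m)})=d_1(u',u^{(m)})\gtrsim ck^nT-CP'.$$
The left side is non-negative. So in \eqref{e:final} we may replace it by a small constant times $k^{-1}(ck^nT-CP')$. For $\epsilon\leq c_0/2$ we obtain
$$\zcal_0(H)\gtrsim\frac ck\big(P'+k^nT+kG_m\big)-(\epsilon+C\delta)\frac Pk .$$
Finally,
$$P\lesssim P'+N_mT+\sum_{i<m}h_ig_i\lesssim C(P'+k^nT+kG_m).$$
Taking $\epsilon$ and $\delta$ small gives $\zcal_0(H)\gtrsim cP/k$.

If there are several singular points, let $Q$ be the union of the exceptional divisors. Filter each $H^0(Q,iN)$ by its components, and define one number $g_i$ for each graded piece. The potential of a graded piece is at most the restriction of $u^{(i)}$ to the corresponding component. So the estimates on $Q$ hold on each component, and the proof applies with $G_m$, $h_ig_i$ and $a_ig_i$ summed over the components.
\end{proof}

\end{document}
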